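\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\sI}{\mathsf I}
\newcommand{\sO}{\mathsf O}
\newcommand{\sB}{\mathsf B}
\newcommand{\sN}{\mathsf N}
\newcommand{\sx}{\mathsf x}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\title{Random band matrices in dimension two:\\ Delocalization and universality beyond the weak localization scale}
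\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a complex Hermitian block band matrix on the $L\times L$ torus, with nearest neighbor hopping and independent $n\times n$ diagonal blocks from the unitary Cauchy ensemble. Its size is $N=nL^2$ and its band width is $W=\sqrt n$. For $W\ge(\log N)^{1/4+\e}$ and at every energy, we prove the following.
\begin{enumerate}[(i)]
\item The rescaled eigenvalues converge to the sine process.
\item For any prescribed region, all but a vanishing fraction of the eigenvectors give it its share of $\mathrm L^2$ mass.
\item In particular, the localization length is at least $\exp(W^{4-\e})$.
\end{enumerate}
The exponent $4$ is the one predicted by physicists in the absence of time reversal symmetry. The previous lower bound for two-dimensional band matrices, obtained for Gaussian entries, was $\exp(W^{1-\e})$.

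The proof reveals the disorder through scattering ports and uses no local law. It has two new ingredients: (1) a selection rule which keeps ports with $n^{1/3-\e}$ channels well coupled to the medium at all scales; (2) a calculus of loop observables, which shows that the conductivity changes by a relative amount of at most $n^{-2+\e}$ per scale.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Band matrices at the critical dimension.}
Random band matrices interpolate between Wigner matrices and random Schr\"odinger operators. The central problem is to find the smallest band width $W$ for which the eigenvectors of an $N\times N$ band matrix are extended and the eigenvalues obey Wigner--Dyson statistics. In dimension one, Bourgade, Yau and Yin \cite{BYY} reached $W\gg N^{3/4}$. The threshold $N^{1/2}$ has since been established from above \cite{YY,ER} and from below \cite{Dr,FZ}, and the critical window is described in \cite{GR}.

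Dimension two is marginal. There the conductance is of order $n=W^2$, and the scaling theory \cite{AALR} subtracts from it a \emph{weak localization} correction of order $\log L$ at length $L$. This gives the localization length $\exp(cW^2)$ and the threshold $W\asymp\sqrt{\log N}$, which is the conjecture usually stated for band matrices \cite{DYYY,ER,LY}. For complex Gaussian entries, delocalization was proved for $W\ge N^\e$ in \cite{DYYY}, and for $W\ge(\log N)^{1+\e}$ by Lai and Yang \cite{LY}. In the other direction, the preprint \cite{OA} establishes pure point spectrum for the real two-dimensional Anderson model, without a bound on the localization length.

Weak localization comes from time reversal symmetry. For complex matrices, the sigma model predicts that it is absent and that the next correction is of order $n^{-1}\log L$. The localization length should then be $\exp(cW^4)$ \cite{Hi,EM}. We prove the corresponding lower bound, with any exponent smaller than $4$, for a band matrix with Cauchy blocks. Two obstacles arise at such lengths.
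\begin{enumerate}[(i)]
\item No local law is available. The uniform entrywise law already fails below $W=\log N$ \cite{LY}, and for $\log L\gg W^2$ the local density of states is expected to be close to zero at most sites \cite{EM}.
\item The volume is too large for a union bound. Regions where our estimates fail must be allowed at every scale.
\end{enumerate}

\subsection{Reduction to ports.}
The mean-field reduction of \cite{BYY} eliminates all of the matrix except one block. We also end with a single block, but we reach it gradually. A Cayley transform represents the disorder by independent Haar unitaries $\zeta_X$ of size $m$, attached to \emph{ports} $X$. A port is \emph{open} as long as $\zeta_X$ has not been revealed. The open ports are connected by a unitary scattering matrix $S$, and $P_{XY}=m^{-1}\|S_{XY}\|_{\HS}^2$ is a doubly stochastic matrix. Closing a port acts on $P$ almost as the elimination of one state of a Markov chain. As the open ports become sparse, $P$ describes transport on larger scales.

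Open ports are B\"uttiker's probes \cite{Bu}. The successive closing of sparser families of ports, the second moment of $P$ as a running conductivity, and weak $\mathrm L^1$ bounds for transmissions are all used in \cite{OA}. In that work ports have one channel and $S$ is symmetric, so that the conductivity is essentially decreasing. Here $P$ is not reversible and we need two-sided estimates.

\subsection{Matched ports and the absence of weak localization.}
When a port is closed, the expected change of the second moment of $P$ is given by an exact formula, see \eqref{voigt}. Its main term is the product of the outgoing and incoming drifts at this port. With time reversal symmetry, this product is a square. Without it, we show that the two drifts are almost uncorrelated: the relative change is $m^{-6}$ per scale, up to small powers of $n$, for $m\approx n^{1/3}$.

This requires that the reflection matrices $S_{XX}$ remain small. They are martingales, so a port left alone would eventually reflect everything. We therefore close preferentially the ports with large reflection. The gain from this selection exceeds the growth of the reflection when $m^3\ll n$. The largest admissible $m$ thus gives $m^{-6}\approx n^{-2}$, which is the predicted order.

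\subsection{The model and results.}
\begin{definition}[Cauchy block band matrix]
Let $n\ge4$ be a power of two, $L\ge3$, $\mathbb T=(\mathbb Z/L\mathbb Z)^2$ and $N=nL^2$. Index a basis of $\mathbb C^N$ by $(x,v,i)$, with $x\in\mathbb T$, $v$ a unit lattice vector and $1\le i\le n/4$. Let $\mathsf T$ exchange $(x,v,i)$ and $(x+v,-v,i)$. For a fixed $g\in(0,1)$, set
$$H=\bigoplus_{x\in\mathbb T}V_x+g\mathsf T,$$
where the $V_x$ are independent $n\times n$ Hermitian matrices with density proportional to $\det(1+V^2)^{-n}$.
\end{definition}

Equivalently, the matrices $U_x=(V_x-\ii)(V_x+\ii)^{-1}$ are Haar distributed \cite{Br}. This is the $n$-orbital form of Lloyd's model \cite{Ll}. The mean value property gives $\E(H-z)^{-1}=(g\mathsf T-z-\ii)^{-1}$ for $\operatorname{Im}z>0$. Hence the eigenvalues $\lambda_j$ have mean density exactly $N\varrho$, where
$$\varrho(E)=\frac1{2\pi}\sum_\pm\frac1{1+(E\pm g)^2}.$$
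They are almost surely simple. We denote the normalized eigenvectors by $\psi_j$.

\begin{theorem}[Delocalization for $\log L\le n^{2-\e}$]\label{thm:que}
For any $\e,E_0>0$ there is $c>0$ such that the following holds for large $n$. For any $L\le\exp(n^{2-\e})$, any interval $I\subset[-E_0,E_0]$ and any $\Lambda\subset\mathbb T$,
$$\E\,\#\Big\{j:\ \lambda_j\in I,\ \Big|\|1_\Lambda\psi_j\|^2-\frac{|\Lambda|}{L^2}\Big|>n^{-c}\Big\}\le n^{-c}N|I|.$$
\end{theorem}

The interval may be arbitrarily short, so this is a probabilistic quantum unique ergodicity at fixed energy. Taking for $\Lambda$ the squares of a fixed partition, we see that most eigenvectors spread over the whole torus. In this sense the localization length is at least $\exp(n^{2-\e})$.

\begin{theorem}[Universality for $\log L\le n^{2-\e}$]\label{thm:univ}
Fix $\e>0$ and $E\in\mathbb R$, and let $n\to\infty$ with $L\le\exp(n^{2-\e})$. Then $\sum_j\delta_{N\varrho(E)(\lambda_j-E)}$ converges in distribution to the determinantal point process with kernel $\frac{\sin\pi(x-y)}{\pi(x-y)}$.
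\end{theorem}

\begin{remark}
The Cauchy law is used in an essential way, and we do not treat Gaussian entries. We also do not prove localization for $\log L\gg n^2$. The assumption that $n$ is a power of two only serves to divide the blocks into equal parts.
\end{remark}

\subsection{Organization of the paper.}
Section \ref{s:ports} describes the closing of ports. Section \ref{s:expl} defines the order in which they are closed and states a multiscale induction. Sections \ref{s:window} and \ref{s:reg} show that $P$ stays close to a Brownian kernel as long as the reflections and the conductivity are controlled. Sections \ref{s:sel} and \ref{s:cond} provide these two controls and contain the main new arguments. The theorems are deduced in Section \ref{s:end}.

\medskip\noindent\emph{Notations.} We fix $E$ and a small $\e$, and we prove the theorems for $\log L\le n^{2-C_1\e}$, with $C_1$ absolute. All estimates are uniform for $|E|\le E_0$. Let $m$ be the power of two in $[n^{1/3-\e},2n^{1/3-\e})$, and
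$$\nu=n/m,\qquad\sigma=\nu^{-1/2},\qquad\delta=\sigma m\asymp n^{-3\e/2},\qquad M=n^{\e/C_0},\qquad R=M^{1/C_0}.$$
Exponents denoted $C$ are absolute. We take $C_0$ large compared to all of them and $\e$ small, so that
$$R^C\ll M,\qquad M^C\ll\delta^{-1},\qquad\delta^{-C}\ll m.$$
An event holds \emph{whp} if its probability is $1-O(n^{-Q})$ for every $Q$. We write $X\prec Y$ if $|X|\le n^\tau Y$ whp for every $\tau>0$. A quantity is \emph{negligible} if it is $\prec n^{-Q}$ for every $Q$, and negligible errors are omitted. For blocks we set $\tr=m^{-1}\Tr$ and $|A|^2=m^{-1}\|A\|_{\HS}^2$, while $\|A\|$ is the operator norm.

Two standard facts are used repeatedly. A function on a product of groups $\mathrm U(m)$ which is $\kappa$-Lipschitz in Hilbert--Schmidt norm is sub-Gaussian with variance $C\kappa^2/m$ \cite{MM}. A matrix martingale of polynomial size, with jumps $\prec v$ and both predictable quadratic variations $\prec v^2$, is $\prec v$ (Freedman's inequality \cite{T2}).

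\section{Closing ports}\label{s:ports}

\subsection{Scattering matrices.}
Let $\mathsf K=g\mathsf T-E$, $\phi^{\rm in}=(\mathsf K+\ii)\psi$ and $\phi^{\rm out}=(\mathsf K-\ii)\psi$. Then $H\psi=E\psi$ is equivalent to $\phi_x^{\rm in}=U_x\phi_x^{\rm out}$ for all $x$. Write $U_x=\Omega'_x(\bigoplus_X\zeta_X)\Omega_x$, with $\nu$ blocks $\zeta_X$ of size $m$ and all factors independent and Haar distributed. The blocks are the ports at $x$, and distances between ports are distances between their sites. After absorbing $\Omega,\Omega'$ in the amplitudes, the equation reads
$$\phi^{\rm out}=S^0\phi^{\rm in},\qquad\phi_X^{\rm in}=\zeta_X\phi_X^{\rm out},\qquad S^0=\Omega\,\frac{\mathsf K-\ii}{\mathsf K+\ii}\,\Omega'.$$
Since $\mathsf T^2=1$, the matrix $S^0$ connects only equal or neighboring sites. The fraction of the flux which changes site is
$$\beta_0=\frac{4g^2}{(E^2+1-g^2)^2+4g^2}\in(0,1).$$

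For a set $\cC$ of \emph{closed} ports, impose $\phi_X^{\rm in}=\zeta_X\phi_X^{\rm out}$ only for $X\in\cC$. This defines almost surely a unitary matrix $S=S(\cC)$ on the open ports. Its rows are indexed by outgoing channels and its columns by incoming ones. Set
$$P_{XY}=|S_{XY}|^2,\qquad s_X=S_{XX},\qquad\gamma_X=1-P_{XX}.$$
Closing one more port $J$ gives, on the remaining ports,
\begin{equation}\label{close}
S'=S+S_{\cdot J}ZS_{J\cdot},\qquad Z=\zeta_J(1-s_J\zeta_J)^{-1}.
\end{equation}
Define $\cL\chi=\chi+S_{\cdot J}Z\chi_J$, again on the remaining ports. From $\phi^{\rm in}=S^*\phi^{\rm out}$, the full outgoing wave is $\cL^*$ applied to its restriction to these ports. We also write $\cL$ for a composition of such maps.

For a real function $\sx$ of the site, define
$$F=S\sx S^*-\sx,\qquad\tilde F=S^*\sx S-\sx,\qquad b(X)=\tr F_{XX},\qquad\tilde b(X)=\tr\tilde F_{XX}.$$
Thus $b=P\sx-\sx$ and $\tilde b=P^T\sx-\sx$. Below, $\sx$ is a coordinate, truncated outside the region under study. The quadratic form of $F$ at $\phi^{\rm out}$ equals $\langle\phi^{\rm in},\sx\phi^{\rm in}\rangle-\langle\phi^{\rm out},\sx\phi^{\rm out}\rangle$, and closed ports do not contribute to it. Hence $F'=\cL F\cL^*$, that is,
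\begin{equation}\label{closeF}
F'=F+S_{\cdot J}ZF_{J\cdot}+F_{\cdot J}Z^*S_{\cdot J}^*+S_{\cdot J}ZF_{JJ}Z^*S_{\cdot J}^*.
\end{equation}
The same formula holds for $\tilde F$, with $S,Z$ replaced by $S^*,Z^*$.

A closing is \emph{adapted} if ports are closed one at a time, and each choice depends only on auxiliary variables (including $\Omega,\Omega'$) and on the $\zeta$'s already revealed. For sets of sites $\sI,\sO$, we write $S_{\sO\sI}$ for the block between their open ports.

\begin{lemma}\label{l:mart}
Let $S'$ be obtained from a given $S$ by an adapted closing, and let $\sI,\sO,\sB$ be disjoint. The following statements and their transposes hold.
\begin{enumerate}[(i)]
\item If only ports of $\sI$ are closed, then $\E\|S'_{\sO\sI}\|_{\HS}^2+\E\|(S'-S)_{\sO\sI^c}\|_{\HS}^2=\|S_{\sO\sI}\|_{\HS}^2$.
\item If only ports of $\sB$ are closed, then $\E\|S'_{\sO\sI}\|_{\HS}^{1/2}\ge\|S_{\sO\sI}\|_{\HS}^{1/2}$.
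\item If in (ii) we have $S_{\sO\sI}=0$, then $\E\|S'_{\sO\sI}\|_{\HS}^{1/2}\le C\|S_{\sO\sB}\|_{\HS}^{1/2}\|S_{\sB\sI}\|_{\HS}^{1/2}$.
\end{enumerate}
In all cases, $\E\|\cL\chi\|^2\le\|\chi\|^2$.
\end{lemma}

\begin{proof}
Replace $\zeta_J$ by $z\zeta_J$ in \eqref{close}. The result is bounded and holomorphic in $|z|<1$. So the entries of $S$ are martingales, and (i) follows because rows have constant norm. Subharmonicity gives (ii). With $G=(1-s_J\zeta_J)^{-1}$, we have
\begin{equation}\label{ward}
Z^*(1-s_J^*s_J)Z=G+G^*-1.
\end{equation}
This has mean at most $1$ by Fatou's lemma, which gives the last claim.

Statement (iii) is a form of the weak $\mathrm L^1$ bound of \cite{AENSS}. Let $\hat\zeta$ equal $\zeta$ on the newly closed ports and $0$ elsewhere. Then $S'_{\sO\sI}=S_{\sO\sB}AS_{\sB\sI}$ with $A=S^*((1-S\hat\zeta)^{-1}-1)$. For a unit vector $v$, the number $f=\langle v,(1-S\hat\zeta)^{-1}v\rangle$ has positive real part. So $\re f^{1/2}$ is a supermartingale and $\E|f|^{1/2}\le\sqrt2$. Polarization gives $\E|\langle u,Av\rangle|^{1/2}\le C\|u\|^{1/2}\|v\|^{1/2}$. Now test $S'_{\sO\sI}$ on two independent Gaussian vectors.
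\end{proof}

\subsection{One port.}
We drop the index $J$ in this subsection.

\begin{lemma}\label{l:one}
If $\gamma\ge1/3$, then $\|Z\|\le\log^3n$ whp. With expectations restricted to a suitable event holding whp, we have $\E Z=0$ and, for fixed $A,B$,
\begin{gather*}
\tr AZ\prec\frac{|A|}m,\qquad(1-\E)\tr AZBZ^*\prec\frac{\|A\|\,|B|}m,\qquad\E\tr AZBZ^*-\frac{\tr A\tr B}\gamma\prec\frac{|A|\,\|B\|}{m^2},\\
|AZB|\prec|A|\,|B|,\qquad\E|AZB|^2\le4|A|^2|B|^2.
\end{gather*}
\end{lemma}

\begin{proof}
By \cite[Theorem 1]{BG}, $\E\|(s\zeta)^j\|_{\HS}^2\le Cmj^2(1-\gamma+j/m)^j$ for $j^6<m$. So $\|(s\zeta)^j\|\le1/2$ whp for $j=\lceil\log^2n\rceil$. This event is invariant under $\zeta\to e^{\ii\alpha}\zeta$, and on it $Z$ is bounded and Lipschitz with constants $\prec1$. This gives $\E Z=0$ and the first two bounds, the second also with the roles of $A,B$ exchanged.

Let $\Theta=ZBZ^*$ and $G=(1-\zeta s)^{-1}$. Left invariance of the Haar measure gives the Schwinger--Dyson identity
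\begin{equation}\label{sd}
\E[\tr G\ \tr\Theta A]=\E[\tr\Theta\ \tr G^*A].
\end{equation}
For integrability, apply it with $(1-n^{-Q})\zeta$ in place of $\zeta$. Since $\E G=1$, the concentration bounds give $\E\tr\Theta A=\tr A\,\E\tr\Theta+O_\prec(m^{-2}|A|\,\|B\|)$. The choice $A=1-s^*s$ and \eqref{ward} determine $\E\tr\Theta$. The fourth bound follows from the first in the singular bases of $A,B$, and the fifth follows from the third.
\end{proof}

If $\|s\|\le\delta^{1/2}$, the series $Z=\sum_j\zeta(s\zeta)^j$ can be truncated at a bounded order. The Weingarten formula \cite{CS} and second order freeness \cite{MSS} then give the following rule. Call a \emph{trace polynomial} in $A_1,\dots,A_l$ a bounded linear combination of products of normalized traces in which each $A_i$ appears once, interlaced with words in $s,s^*$. The expectation of a normalized trace of a word in $Z,Z^*$ and the $A_i$ is a trace polynomial. So is $m^2$ times the covariance of two such traces. Moreover,
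\begin{align}
\E\tr AZBZ^*&=\gamma^{-1}\tr A\tr B+m^{-2}\,(\text{trace polynomial in }A,B),\label{w1}\\
m^2\,\E\big[\tr AZ\ \overline{\tr BZ}\big]&=\gamma^{-1}\tr AB^*+\gamma^{-2}\tr As^*\tr sB^*+O(m^{-2}\|A\|\,\|B\|).\label{w2}
\end{align}

\subsection{Many ports.}
For a set $B$ of ports, let $T[P]=P(1-1_BP)^{-1}$. Its restriction to $B^c$ is the chain $P$ observed only on $B^c$. The next lemma assumes nothing on $S$, and it will be applied in the bad regions.

\begin{lemma}\label{l:many}
Let $S$ be a contraction on at most $\sN$ ports, where $m\le\sN\le n^C$, and close a fixed set $B$.
\begin{enumerate}[(i)]
\item On $A=B^c$ we have $\|P'-T[P]\|_{\infty\to1}\prec m^{-1/40}\sN$.
\item For $\theta\ge1/m$, all but $O_\prec(m^{-1/20}|B|/\theta)$ ports $X\in A$ satisfy $|(S'-S)_{XA}|^2\le8P(X,B)+\theta$. The same holds for columns.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa=m^{-1/10}$ and $r=1-\kappa$. Let $S^r$ be the result of closing with $r\zeta$.

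\emph{Comparison of $S'$ and $S^r$.} With $U=\zeta S_{BB}$ and $\Psi=(1-U)^{-1}\zeta S_{BA}$, we have $S'-S^r=\kappa S_{AB}(1-rU)^{-1}\Psi$. As $S$ is a contraction,
$$\|S_{AB}(1-rU)^{-1}\|^2\le2/\kappa,\qquad\Psi\Psi^*\le2\re(1-U)^{-1}-1.$$
Put $\kappa'=\sqrt\kappa$ and $G'=(1-(1-\kappa')U)^{-1}$. Then $2\re G'\ge\kappa'G'^*G'$. Hence $1-U$ has at most $8\kappa'\re\Tr G'$ singular values below $\kappa'$. The trace concentrates around its mean $m|B|$. So whp all but $C\kappa'm|B|$ singular values of $S'-S^r$ are $O(\kappa^{1/4})$. This matrix has rank at most $m|B|$ and norm at most $2$. Therefore
\begin{equation}\label{soft}
\|S'-S^r\|_{\HS}^2\le C\kappa^{1/2}m|B|,
\end{equation}
and its trace norm is at most $C\kappa^{1/4}m|B|$.

\emph{Proof of (ii).} The bound on $\Psi\Psi^*$, applied with $r\zeta$, gives $\E|(S^r-S)_{XA}|^2\le P(X,B)$. The norm $|(S^r-S)_{XA}|$ fluctuates by $O_\prec(\kappa^{-2}/m)$. Combine this with \eqref{soft}.

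\emph{Proof of (i).} Fix functions $|u|,|v|\le1$ on $A$. Let $G=(1-r\hat\zeta S)^{-1}$ and $\Theta=GuG^*$. The derivation of \eqref{sd} gives, for $K\in B$ and any fixed $Y$,
$$\E[\tr G_{KK}\tr(\Theta Y)_{KK}]=\E[\tr\Theta_{KK}\tr(G^*Y)_{KK}].$$
Again $\E G=1$. So for $\|Y\|\le1$,
$$\E\tr(\Theta Y)_{KK}=\iota_K\tr Y_{KK}+O(\kappa^{-6}m^{-2}),\qquad\iota_K=\E\tr\Theta_{KK}.$$
For $K\in A$ this holds without error, and $\iota_K=u_K$. Take $Y=S^*fS$ with $|f|\le1$. We find that $o_X=\E\tr(S\Theta S^*)_{XX}$ satisfies $\|o-P\iota\|_1\le C\sN\kappa^{-6}m^{-2}$. Also $\iota=r^2o$ on $B$. Solving this linear system loses a factor $\kappa^{-1}$. Replacing $r$ by $1$ in its solution on $A$ costs at most $2\kappa|B|$ in $\ell^1$.

Finally, $m^{-1}\Tr vS^ruS^{r*}$ is sub-Gaussian with variance $C\kappa^{-4}\sN/m^2$. A union bound over the at most $4^{\sN}$ pairs of sign vectors, together with the trace norm bound above, concludes the proof.
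\end{proof}

\section{The exploration}\label{s:expl}

\subsection{Definition.}
Set
$$k_0=\lceil10^4C_0/\e\rceil,\qquad t_k=2k\log M,\qquad\ell_k=M^k2^{(k-k_0)_+/2}.$$
Let $k_f$ be the last $k$ with $\ell_k\le L/M$, or $0$ if there is none. All ports are open at time $0$. We alternate \emph{window} $k$, which is the time interval $(t_k,t_{k+1}]$, and \emph{stage} $k+1$, which takes place at time $t_{k+1}$. We stop after stage $k_f$.

Let $\rho_t$ be the mean number of open ports per site. For $t\in(t_{k-1},t_k]$, define the conductivity
$$\beta(t)=\nu^{-1}\,\E\sum_{X\text{ at }0}\sum_YP_{XY}\min(|X-Y|,R^5\ell_k)^2.$$
We write $\rho_k,\beta_k$ for the values just before stage $k$. Consider the lazy simple random walk which moves with probability $\beta$. Let $q[\beta,\rho]$ be its law after a geometric number of steps, at least one, of mean $\nu/\rho$. At stage $k$ the \emph{ideal kernel} and the deviation from it are
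$$\bar P_{XY}=\min\big(q[\beta_k,\rho_k](X-Y)/\rho_k,\ \sigma^2\log^2n\big),\qquad D=P-\bar P.$$
For $q=q[\beta,\rho]$ and $q'=q[\beta,\rho']$, with $\rho'\le\rho/2$ and $\ell'=(\nu/\rho')^{1/2}$, we have
\begin{equation}\label{kernel}
q'=\frac{\rho'}\rho\,q+\Big(1-\frac{\rho'}\rho\Big)q*q',\qquad\frac{|\nabla^jq'(y)|}{\rho'}\le\frac{C\sigma^2e^{-c|y|/\ell'}}{(1+|y|)^j}\quad(j=1,2,3).
\end{equation}
The identity holds for every $\rho'\le\rho$. The inequality is the standard bound on the massive lattice Green function.

The rules are as follows.
\begin{itemize}
\item\emph{Window $k$.} Each open port is closed at rate $1$. The rate is $2$ if the port was marked at a stage $j\le k-k_0$.
\item\emph{Marking at stage $k\ge1$.} Let $\varphi(s)=\tr(s^*s)^{k_0}$. An unmarked open port is marked if $\varphi(s_X)$ exceeds the deterministic median of this quantity among unmarked open ports.
\item\emph{Cleaning at stage $k\ge1$.} There are $100$ rounds, with thresholds $\theta_1=1/R$ and $\theta_{j+1}=\theta_j^{1/5}$. Let $d$ be the current range, defined below. In round $j$, each site is a center with probability $d^{-2}\log^2n$. In the ball of radius $10d$ around each center, flag a smallest set of ports whose deletion leaves $\|D\|\le\theta_j$ in this ball. Then repeat $\lfloor\sqrt{\log n}\rfloor$ times: flag the ports whose row or column of $P$ gives mass more than $\theta_j^{1/2}$ to the ports newly flagged at the previous step, within distance $2d$. Finally, close each flagged port which has at most $\delta^{1/4}\nu$ flagged ports within distance $\ell_k$.
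\end{itemize}
Ties are broken at random, so the law of the process is invariant under lattice translations and rotations. Cleaning will almost never close a port. Its role is to repair the rare bad regions.

These rules are applied to local matrices, as follows. Each window and each cleaning round is a \emph{layer} $i$, with a decision radius $r_i$ and a range $d_i$. We take $d_0=1$ and
$$r_i=10d_{i-1},\ \ d_i=R^3\ell_{k+1}\ \text{ for window }k;\qquad r_i=d_{i-1}\log n,\ \ d_i=r_i\log^2n\ \text{ for a round.}$$
So all ranges at stage $k$ are at most $R^4\ell_k$. For $\Lambda\subset\mathbb T$, let $\cC_i(\Lambda)$ be the set of ports $X$ closed in a layer $i'\le i$ with $B(X,r_{i'})\subset\Lambda$. When a rule refers to $S$ in a ball, it is read from $S(\cC_i(\Lambda))$. Here $i$ is the last completed layer and $\Lambda$ is the $3d_i$-neighborhood of the ball. By induction, $\cC_i(\Lambda)$ depends only on the variables in $\Lambda$. Moreover, increasing $i$ or $\Lambda$ is an adapted closing.

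\subsection{The induction.}
A \emph{cell} at stage $k$ is a square of side $\lceil n^{-1/10}\ell_k\rceil$ in a grid on the region under study. It is \emph{balanced} if it contains $(1+O(n^{-1/10}))\rho_k$ open ports per site. Stage $k$ is \emph{regular} at $x$ if, in $B(x,R^5\ell_k)$, the cleaning closes no port, all cells are balanced, and the local matrix satisfies $\|D\|\le\delta^{1/2}$. Define
$$\mathfrak f_i(a,a')=\sup_{x,\Lambda}\E\big\|S(\cC_i(\Lambda))_{B(x,a')^c,\,B(x,a)}\big\|_{\HS}^{1/2}.$$
The supremum also runs over the transposed block and over all times in layer $i$. The induction hypotheses are the following.
\begin{enumerate}[(a)]
\item $|\beta_k-\beta_{k-1}|\le1/n$ and $\beta_0/2\le\beta_k\le(1+\beta_0)/2$.
\item The mean of $\varphi$ over the ports left unmarked at stage $k$ is at most $y_*=(M^{C_2}\delta)^{2k_0-1}$, and the median used at this stage is at most $4y_*$. Here $C_2$ is absolute.
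\item $\mathfrak f_i(d_i,2d_i)\le n^{-(\log n)/2}$.
\item Stage $k$ is regular at a given site with probability at least $1-n^{-10^6}$.
\end{enumerate}

\begin{theorem}[Stability of the diffusive regime]\label{thm:ind}
Let $\log L\le n^{2-C_1\e}$. Then (a)--(d) hold up to stage $k_f$. At each stage $k\le k_f$, in any given ball of radius $n^C\ell_k$, whp the cleaning closes no port, all cells are balanced, and
\begin{equation}\label{strong}
\|S_{XY}\|\prec M^C\sigma\quad(X\ne Y),\qquad\|s_X\|\prec M^C\delta,\qquad\|D\|\le\delta.
\end{equation}
\end{theorem}

The induction step has three parts.

\emph{First step.} Suppose that (a), (b) hold up to $k$, and that (c), (d) hold before stage $k$. Section \ref{s:reg} deduces the whp statements of the theorem at all stages up to $k$. This gives (d) at stage $k$.

\emph{Second step.} Lemma \ref{l:loc} then gives (c) for the rounds of stage $k$ and for window $k$.

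\emph{Third step.} Sections \ref{s:sel} and \ref{s:cond} give (b) and (a) at $k+1$.

Every whp statement is derived directly from (a)--(d), by going back a bounded number of stages or to stage $0$. The constants therefore do not deteriorate with $k$. At stage $0$, concentration for $\Omega,\Omega'$ gives $\|S_{XY}\|,\|F_{XY}\|,\|\tilde F_{XY}\|\prec\sigma$ for all $X,Y$, as well as $\|D\|\prec1/m$ and $b,\tilde b\prec\sigma/m$.

By (c), rows and columns of $S$ have negligible mass beyond distance $3d_i$. By Lemma \ref{l:mart}(i), closings beyond this distance change them negligibly. Hence, up to negligible errors, the quantities attached to a port at stage $k$ are \emph{local}: they depend only on the variables within distance $R^C\ell_k$.

\subsection{Counting ports.}
Each marking halves the density of unmarked ports, and by (d) cleaning is rare. This gives $\rho_k\ell_k^2\asymp\nu$. The \emph{density defect} of a ball of radius $R^5\ell_k$ is $\nu^{-1}$ times the sum, over its cells, of the absolute difference between the number of open ports and $\rho_k$ times the area.

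\begin{lemma}\label{l:count}
At stage $k$, a ball of radius $\ell_k$ contains $O_\prec(\nu)$ open ports. If the cleanings of the last $k_0$ stages are ignored, all cells are balanced whp. The same then holds during window $k$, with $\rho_t$ in place of $\rho_k$. The density defect is $\prec R^CM^{-2}\delta^{1/4}$ before the cleaning and $\prec R^C\delta^{1/4}$ after it.
\end{lemma}

\begin{proof}
Let $\nu z_k$ be the $\mathrm L^p$ norm of the count. The set of open ports has dependence range $R^C\ell_k$. So the Marcinkiewicz--Zygmund inequality gives $z_{k+1}\le C_p(1+R^CM^{-1}z_k)$, and $z_k$ is bounded.

Given stage $(k-k_0)_+$ and without cleaning, ports survive independently. Their survival probabilities form a stationary field whose dependence range is far below the side of a cell. A cell contains at least $n^{2/5}$ ports on average, and the second claim follows.

By (d) and independence, at each of these earlier stages the irregular sites of our ball are whp covered by $\log n$ balls of radius $R^C$ times the scale of that stage. In each of them the cleaning closes at most $R^C\delta^{1/4}\nu$ ports. Each window keeps a fraction at most $M^{-2}$ of these. This gives the last claim.
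\end{proof}

\section{Analysis of one window}\label{s:window}

A \emph{local run} of window $k$ performs only the closings in a region $\mathfrak B$ of diameter at most $R^C\ell_{k+1}$. Matrices are then restricted to the $O_\prec(M^C\nu)$ ports within distance $R^6\ell_{k+1}$ of $\mathfrak B$. Once (c) is known for this window, the local run agrees with the true process away from the boundary of $\mathfrak B$. We denote by $B$ the set of ports closed by time $t$, and by $P$ the initial matrix.

\subsection{The classical approximation.}
When $J$ is closed, $P'=P+P_{\cdot J}P_{J\cdot}/\gamma_J+\Delta_J$, where
$$\Delta_J(X,Y)=2\re\tr S_{XY}^*S_{XJ}ZS_{JY}+|S_{XJ}ZS_{JY}|^2-P_{XJ}P_{JY}/\gamma_J.$$
Extend $\Delta_J$ by zero and let $\cM=\sum_{J\in B}\Delta_J$. Each $\Delta_J$ is supported on ports which are closed after $J$ or not at all. Gaussian elimination therefore gives the exact identity
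\begin{equation}\label{schur}
P(t)=T\ \text{ on the open ports},\qquad T=T[P+\cM].
\end{equation}
It also shows that the open rows of the \emph{sweep} $\cS=1+T1_B$ represent the composition of the maps $u\mapsto u+P_{\cdot J}u_J/\gamma_J$. These rows are nonnegative and their column sums are at most one. We define $\tilde\cS$ in the same way from $P^T$.

\begin{lemma}\label{l:window}
Suppose that initially $\|D\|\le\theta:=\theta_{101}$. Then whp $P_{JJ}=o(1)$ throughout the local run, $\|\cM\|\prec m^{-1/2}$, and $(1-1_BP)^{-1}$ is bounded by $M^C$ on every $\ell^p$. For $p\ge2$ and $f\ge0$,
\begin{equation}\label{expand}
\|P(t)f\|_p\prec\theta^{2/p}\|f\|_p+M^C\sigma^{2-2/p}\|f\|_1,
\end{equation}
and likewise for $P(t)^T$. The bound \eqref{expand} persists during the next cleaning. If the off-diagonal blocks of $S$ remain $\prec M^C\sigma$, then $\|\cM\|\prec M^Cm^{-2}$.
\end{lemma}

\begin{proof}
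Stop when some $\gamma_J$ falls below $1/3$. Lemma \ref{l:one} gives $\|\Delta_J\|_{\HS}\prec m^{-1/2}$ and
\begin{align*}
\E\|(\Delta_J-\E\Delta_J)u\|_2^2&\prec m^{-2}\Big(\max_{X\ne J}\|S_{XJ}\|^2+\sum_{X\ne J}\|S_{XJ}\|^4\Big)\sum_YP_{JY}u_Y^2,\\
|\langle v,\E\Delta_Ju\rangle|^2&\prec m^{-3}\sum_XP_{XJ}v_X^2\sum_YP_{JY}u_Y^2.
\end{align*}
For the first line we used $\sum_X|(SuS^*)_{JX}|^2\le\sum_YP_{JY}u_Y^2$. The bracket is at most $1+m$. The transposed bounds are the same. For each $X$, the sum of $P_{XJ}+P_{JX}$ over the closing times is $\prec1$, since its compensator grows at rate at most $4$. Freedman's inequality gives $\|\cM\|\prec m^{-1/2}$.

If the blocks are $\prec M^C\sigma$, the bracket is $\prec M^C\sigma^2$ and $\|\Delta_J\|_{\HS}\prec M^C\sigma/m$. The entries of $\E\Delta_J$ are then $\prec M^C\sigma^4m^{-2}$. This gives the improved bound.

Next, $\|Pu\|_2\le\theta\|u\|_2+O_\prec(\sigma)\|u\|_1$. So the entries of $P^{j_0}$ are $\prec\sigma^2$ for a bounded $j_0$. Each port stays open independently with probability at least $M^{-4}$. Hence whp the walk leaves $B$ within $j_0$ steps with probability at least $M^{-5}$, from any starting point, and so does the reversed walk. This bounds $(1-1_BP)^{-1}$ and gives
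$$0\le T[P]\le\sum_{j\le j_0}P^j+M^C\sigma^2\ \text{ entrywise},\qquad\|T-T[P]\|\prec M^Cm^{-1/2}.$$
In particular $P_{JJ}(t)=o(1)$, and we never stop. Both $D$ and the open block of $T-T[P]$ are $\prec1$ on $\ell^\infty$. By interpolation they are $\prec\theta^{2/p}$ on $\ell^p$. Writing $P=\bar P+D$ in $P^j$ proves \eqref{expand}.

A cleaning round closes a set $B$ of at most $M^C\delta^{1/4}\nu$ ports in our region. Close them at rate one. By \eqref{expand}, $\|P1_B\|+\|1_BP\|\prec\theta$. By \eqref{schur}, $P$ then changes by $O_\prec(\theta)$ in norm, and we interpolate as before.
\end{proof}

\begin{lemma}[Flatness]\label{l:flat}
Suppose that $\|D\|\le\theta$ holds locally whp after each stage up to $k$. Then $\|S_{XY}\|\prec M^C\sigma$ for $X\ne Y$, and $s_X$ moves by $O_\prec(M^C\sigma)$ in each layer. This holds up to and including the local runs of window $k$.
\end{lemma}

\begin{proof}
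Let $y(t)=\E\sum_{X\ne Y}P_{XY}(t)^p$, summed over $\mathfrak B$, with time counted from the start of the window. As long as $X,Y$ are open, $S_{XY}$ is a martingale whose jumps satisfy $|S_{XJ}ZS_{JY}|^2\prec P_{XJ}P_{JY}$. The Burkholder--Rosenthal inequality bounds the $2p$-th moment of its increment by the time integral of $\E(\sum_{J\ne X,Y}P_{XJ}P_{JY})^p$, up to a factor $\prec1$. A pair stays open from $t'$ to $t$ with probability at most $e^{-2(t-t')}$. Applying \eqref{expand} to the off-diagonal part of each column, we obtain
$$e^{2t}y(t)\le C_p\,y(0)+\theta\sup_{t'\le t}e^{2t'}y(t')+\nu^2(M^C\sigma^2)^p.$$
A window thus gains a factor $M^{-4}$, while the volume grows by $R^CM^2$. Without the exponential factors, the same inequality holds for a cleaning round, and for suprema in time in any local run. Going back a number of stages depending on $p$, we get $P_{XY}\prec M^C\sigma^2$.

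By Lemma \ref{l:one} and $\sum_JS_{XJ}S_{XJ}^*\le1$, the matrix quadratic variations of $S_{XY}$ in one layer are now $\prec M^C\sigma^2$. This includes the case $X=Y$. So the increment is $\prec M^C\sigma$ in operator norm. The quantity $\E\sum_{X\neq Y}\|S_{XY}\|^{2p}$ then obeys the same contraction as $y$.
\end{proof}

Suppose now that the whp statements of Theorem \ref{thm:ind} hold up to stage $k$, except that we only know $\|D\|\le\delta^{1/10}$. Let $\bar T$ be the ideal kernel with parameters $(\beta_k,\rho_t)$, evaluated on all ports open at $t_k$. Set $\eta=n^{-1/20}$. Since cells are balanced, sums over ports can be replaced by sums over sites. Then \eqref{kernel} gives $T[\bar P]=\bar T+O(\eta)$ on every $\ell^p$, away from the boundary of $\mathfrak B$. We use the resolvent identity
\begin{equation}\label{resolv}
T[P_1]-T[P_2]=(1+T[P_2]1_B)(P_1-P_2)(1+1_BT[P_1]).
\end{equation}
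The off-diagonal part of a row of $P$ has $\ell^2$ norm $\prec M^C\sigma$. It follows that
\begin{equation}\label{rows}
\|T-\bar T\|\le\delta^{1/20},\qquad\|T_{X\cdot}-P_{X\cdot}-P_{X\cdot}1_B\bar T\|_1\le\delta^{1/20},
\end{equation}
and similarly for columns. We note three consequences, which remain valid near the boundary because $T[\bar P]$ increases with $B$.
\begin{enumerate}[(T1)]
\item A row of $\cS$ has total mass at most $M^C$, and mass at most $R^C$ in any ball of radius $R^C\ell_k$. Its off-diagonal entries are $\prec M^C\sigma^2$.
\item Rows and columns of $P(t)$ have mean displacement $O(R^5\ell_k+(\nu/\rho_t)^{1/2})$.
\item Their mass beyond distance $R^{1/2}\ell_{k+1}$ is $o(1)$.
\end{enumerate}

\subsection{Locality.}

\begin{lemma}\label{l:loc}
Suppose that (c) holds before layer $i$. If layer $i$ is a round, assume that whp it closes no port in a given ball of radius $3d_i$. If it is window $k$, assume the whp statements of Theorem \ref{thm:ind} up to stage $k$. Then (c) holds for layer $i$.
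\end{lemma}

\begin{proof}
Remove from $\Lambda$ a circular wall of radius $a'$ and width $4$. No wave crosses it, and its two sides are independent. Restoring the wall closes only ports within distance $3r_i$ of the circle. Lemma \ref{l:mart}(iii) gives
$$\mathfrak f_i(a,a'')\le C\,\mathfrak f_i(a,a'-3r_i)\,\mathfrak f_i(a'+3r_i,a'').$$
Using $\log n$ annuli, it suffices to prove $\mathfrak f_i(a,a+3h)\le1/n$ for $h=d_i/(10\log n)$ and $d_i\le a\le2d_i$.

Let $\mathfrak B$ be the middle third of this annulus, and let $\sI,\sO$ be the inner and outer components of $\mathfrak B^c$. By Lemma \ref{l:mart}(ii), we may assume that $\Lambda$ contains the $2r_i$-neighborhood of $\mathfrak B$. By (i), it suffices to bound $S_{\sO\sI}$ after running layer $i$ in $\mathfrak B$ only, starting from $\cC_{i-1}(\Lambda)$.

At the start, $\E\|S_{\sO\sI}\|_{\HS}^{1/2}$ is negligible. Indeed, remove from $\Lambda$, one by one, polynomially many discs of radius $d_{i-1}/2$ which form a wall in the middle of $\mathfrak B$. At the end $S_{\sO\sI}=0$. By Lemma \ref{l:mart}(i), each removal changes this block by a matrix whose half moment is at most $\mathfrak f_{i-1}(d_{i-1},2d_{i-1})$. (For $i=1$ the block is zero from the start.)

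Closing ports of $\mathfrak B$ is a perturbation of polynomial rank, so events of negligible probability can be discarded. This settles the case of a round.

For a window, let $f$ be the distance to $x$, clipped to $[a+h,a+2h]$. Fix a large $p$, and set $u=R\ell_{k+1}$ and
$$\mathcal W=\sum_{X,Y}P_{XY}\big((u+|f_X-f_Y|)^p-u^p\big).$$
Closing $J$ adds at most $4P_{XJ}P_{JY}$ to the mean of $P_{XY}$. For $0\le z'\le z$,
$$(u+z+z')^p\le(u+z)^p\,(e+2^p1_{z'>u/p}).$$
By (T3), the drift of $\mathcal W$ is therefore at most $C(\mathcal W+n^Cu^p)$, with $C$ independent of $p$. Gronwall's lemma gives $\E\|S_{\sO\sI}\|_{\HS}^2\le n^C(2u/h)^p$ on an event holding whp. Since $h\ge Ru$, a large $p$ concludes the proof.
\end{proof}

\section{Regularity of the medium}\label{s:reg}

This section carries out the first step of the induction. As in multiscale analysis \cite{FS}, we use that bad regions are few. We then show that they disappear.

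\subsection{Dilution of the bad regions.}
Let $a_k^-(x)$ and $a_k(x)$ be the values of $\nu^{-1}\|D\|_{\infty\to1}$ on $B(x,R^5\ell_k)$, before and after the cleaning.

\begin{lemma}\label{l:cut}
We have $a_k^-\prec R^CM^{-1}\delta^{1/4}$.
\end{lemma}

\begin{proof}
Closing a set $B$ changes $S$ by a matrix of rank at most $m|B|$. It therefore changes $\langle v,Pu\rangle$ by $O(|B|)$ when $|u|,|v|\le1$. So $a_k\prec a_k^-+R^C\delta^{1/4}$. Since $a_k\prec R^C$ in any case, it suffices to prove
\begin{equation}\label{dilute}
a_{k+1}^-(x)\prec R^CM^{-1}\big(\max_ya_k(y)+\delta^{1/4}\big)
\end{equation}
and to iterate. Here $y$ runs over an $\ell_k$-net of $B(x,R^6\ell_{k+1})$.

Let $A$ be the set of ports which survive the window. By Lemma \ref{l:many}(i) and (a), we only have to compare $T[P]$ with $\bar T$ on $A$. Let $|u|\le1$ be supported on the ports of $A$ near $x$. Put $f=\bar Tu$ and $h=f+1_A(u-f)$. On $A$ we have $T[P]u-f=(1+T[P]1_B)(Ph-f)$, and this sweep contracts $\ell^1$. So we must bound the $\ell^1$ norm of
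\begin{equation}\label{resid}
(Ph-f)_X=\sum_YD_{XY}(f_Y-f_X)+\big(D1_A(u-f)\big)_X+e_X,
\end{equation}
where $e$ is the same expression with $\bar P$ in place of $D$.

By \eqref{kernel}, $f$ oscillates by $O_\prec(R^C/M)$ on balls of radius $R^5\ell_k$. Also, $e$ would vanish if sums over ports were sums over sites. By (d) and independence, the irregular sites are whp covered by $R^C$ such balls. Lemma \ref{l:count} thus gives $\|e\|_1\prec R^CM^{-1}\delta^{1/4}\nu$. In the first two terms of \eqref{resid}, the regular balls contribute at most $M^C\delta^{1/2}\nu$.

On an irregular ball, the first term contributes $O_\prec(R^CM^{-1}a_k\nu)$. For the second, $A$ is contained in an independent sample $(\xi_Y)$ of density $M^{-2}$. As in \cite{RV}, symmetrization, the contraction principle and Khintchine's inequality give
$$\E\sup_{|v|\le1}\sum_Y\xi_Y|(D^Tv)_Y|\le M^{-2}\|D\|_{\infty\to1}+CM^{-1}\sum_X\|D_{X\cdot}\|_2\le CM^{-1}\|D\|_{\infty\to1}.$$
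By bounded differences, this supremum fluctuates by $O_\prec(R^C\sqrt\nu)$. This proves \eqref{dilute}.
\end{proof}

\subsection{Cleaning.}

\begin{lemma}\label{l:clean}
After each cleaning for which (c) holds, we have $\|D\|\le\theta_{101}$ locally whp.
\end{lemma}

\begin{proof}
We work in a ball of radius $R^5\ell_k$, which we shrink slightly at each round. Let $\sN_j$ be the least number of ports whose deletion leaves $\|D\|\le\theta_j/2$ there, before round $j$.

Grothendieck's factorization theorem \cite{Pi} provides probability weights $\mu,\mu'$ such that
$$|\langle v,Du\rangle|\le2\|D\|_{\infty\to1}\|v\|_{\mathrm L^2(\mu)}\|u\|_{\mathrm L^2(\mu')}.$$
Delete the ports of weight larger than $\theta_1/(4\|D\|_{\infty\to1})$. With Lemma \ref{l:cut}, this shows $\sN_1\prec R^CM^{-1}\delta^{1/4}\nu$.

In round $j$, the centers flag at most $R^C\sN_j$ ports, and $\|D\|\le C\theta_j$ on the other ports. The next step flags at most $2\theta_j^{-1/2}$ times as many. From then on, a newly flagged set $G$ satisfies $\|P1_G\|_2^2+\|P^T1_G\|_2^2\le C\theta_j^2|G|$ on the unflagged ports. Here $1_G$ is the indicator vector, and $\bar P$ contributes little because $|G|\le\delta^{1/4}\nu$. So each further step multiplies the number of new flags by at most $C\theta_j$, and the flagging stops before the last step.

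In total at most $R^C\sN_j\le\delta^{1/4}\nu$ ports are flagged, so all of them are closed. Every other row and column gives them mass $\prec\theta_j^{1/2}$. By Lemma \ref{l:many}(ii) and the Cauchy--Schwarz inequality, the rows and columns of $P$ change by $O_\prec(\theta_j^{1/4})$ in $\ell^1$, with $O_\prec(R^Cm^{-1/20}\sN_j)$ exceptions. Hence $\sN_{j+1}\prec R^Cm^{-1/20}\sN_j$, and $\sN_{101}=0$.
\end{proof}

Lemma \ref{l:flat} now applies and gives the first bound in \eqref{strong}. By (b), an unmarked port has $\|s_X\|\le(4my_*)^{1/(2k_0)}\le M^C\delta$. The ports marked more than $k_0+j$ stages earlier have relative density $O(M^{-j})$. Since $s_X$ moves by $O_\prec(M^C\sigma)$ per layer, the second bound in \eqref{strong} follows.

We apply $\|A\|^2\le C\|A\|_{\infty\to1}\|A\|_{1\to\infty}$ to the off-diagonal part of $D$. Before the cleaning, this gives
$$\|D\|\prec M^C\delta^{1/8}.$$
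Thus whp no port is flagged, and by Lemma \ref{l:count} all cells are balanced. In particular, \eqref{rows} is available. It remains to improve the bound on $D$.

\subsection{The drift.}

\begin{lemma}\label{l:drift}
At stage $k$ and in the local runs of window $k$, we have $b,\tilde b\prec M^Cm^{-2}\ell_k$. All blocks of $F$ and $\tilde F$ are $\prec M^Cm^{-1}\ell_k$.
\end{lemma}

\begin{proof}
By \eqref{closeF}, $b(t)=\cS(b+\vartheta)$, where $\vartheta(X)$ is the sum of
\begin{equation}\label{db}
\vartheta_J(X)=2\re\tr S_{XJ}ZF_{JX}+\tr S_{XJ}ZF_{JJ}Z^*S_{XJ}^*-P_{XJ}b(J)/\gamma_J
\end{equation}
over the ports $J$ closed before $X$. We have $\sum_J|F_{JX}|^2\le\|F\|^2\le M^C\ell_k^2$. So Lemma \ref{l:one} gives $\vartheta\prec M^Cm^{-2}\ell_k$.

Suppose that $b\prec\alpha$ at stage $k$. We claim that $\bar Tb\prec R^C\alpha$. Its mean vanishes by symmetry. Resample the variables in one square of side $\ell_k$. This changes $b$ only within distance $R^C\ell_k$. It does not change the sum of $b$, because $\sum_X(Pf-f)_X=0$ for every function $f$. Hence, by \eqref{kernel}, it changes $\bar Tb$ at distance $j\ell_k$ by $O_\prec(R^C\alpha/(1+j))$. The Efron--Stein inequality in $\mathrm L^p$ proves the claim.

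With \eqref{rows}, the new drift is $\prec R^C\alpha+M^Cm^{-2}\ell_k$. Since $\ell_{k+1}\ge M\ell_k$, iteration gives the first bound.

By Lemma \ref{l:one}, the martingale part of the increment of $F_{XY}$ is $\prec M^C\sigma\ell_k$. Its predictable part is $\prec M^C(\max|b|+m^{-3/2}\ell_k)$. We iterate in the same way.
\end{proof}

\subsection{Contraction to the ideal kernel.}

\begin{lemma}\label{l:contr}
Let $\cE$ be a stationary local real matrix on the ports of stage $k$, of range $R^C\ell_k$, with $\|\cE\|\prec\alpha$ locally. Assume that the following quantities are $\prec\eta'$, with lengths in units of $\ell_k$:
\begin{itemize}
\item the entries of $\cE$;
\item the sums and first moments of its rows and columns;
\item the expected second moments of its rows.
\end{itemize}
Let $T_1,T_2$ be within $\delta^{1/20}$ of $\bar T$ in norm, and let $A$ be the set of ports which survive window $k$. Then
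$$\|1_A(1+T_11_B)\cE(1+1_BT_2)1_A\|\prec R^CM^{-1/4}\alpha+M^C\eta'.$$
\end{lemma}

\begin{proof}
We may take $T_1=T_2=\bar T$, and we omit the errors $M^C\eta'$. Since $1_B=1-1_A$ and $\|1_A\bar T1_A\|\prec1$, it suffices to bound $1_A\cE1_A$, $\cE\bar T1_A$ (and its transposed analogue), and $1_A\bar T\cE\bar T1_A$.

For the first we use \cite{T1}. If $Y$ is a Hermitian $\sN\times\sN$ matrix and $\Pi$ is a random coordinate projection of density $\rho$, then $\|\Pi Y\Pi\|$ has $\mathrm L^{2\log\sN}$ norm at most $C\log\sN\,(\max|Y_{ij}|+\sqrt\rho\,\|Y\|)$. This gives $\|1_A\cE1_A\|\prec\alpha/M$.

Next, consider a square of side $\ell_k$ at distance $j\ell_k$ from a port $Y$. Subtract from $\bar T_{\cdot Y}$ its affine approximation on this square. By \eqref{kernel}, the column $(\cE\bar T)_{\cdot Y}$ has root mean square $\prec R^C\alpha\sigma^2(1+j)^{-2}$ there. The square contains $O_\prec(\nu)$ ports and $O_\prec(\nu/M^2)$ survivors. The Schur test over squares gives $\|\cE\bar T1_A\|\prec R^C\alpha/M$.

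Finally, since the column sums are small,
$$(\bar T\cE\bar T)_{XY}=\sum_K(\bar T_{XK}-\bar T_{XY})(\cE\bar T)_{KY}.$$
This is always $\prec R^C\alpha\sigma^2$. So the pairs with $|X-Y|\le M^{3/4}\ell_k$ contribute $R^CM^{-1/2}\alpha$ to the norm. For the other pairs, we show that the entry is $\prec R^CM^{-1/4}\alpha\sigma^2$.

The ports $K$ within $M^{1/2}\ell_k$ of $X$ or $Y$ obey this bound, by \eqref{kernel} and the previous paragraph. Divide the other ports into squares of side $M^{1/4}\ell_k$. On each square, freeze $\bar T_{XK}$ and the Hessian of $\bar T_{KY}$, at a relative cost $R^CM^{-1/4}$. What remains is the average over the square of the second moments of $\cE$. By locality and Hoeffding's inequality, it is $\prec R^CM^{-1/4}\alpha$.
\end{proof}

We apply the lemma to $\cE=D$, with $\eta'=M^C\delta^2$. Its assumptions follow from the first two bounds of \eqref{strong}, the balance of the cells, Lemma \ref{l:drift}, rotation invariance and the definition of $\beta_k$. By \eqref{schur}, \eqref{resolv} and (a), a bound $\|D\|\prec\alpha$ at one stage gives $\|D\|\prec R^CM^{-1/4}\alpha+M^C\delta^2$ at the next. Iteration completes the proof of \eqref{strong}.

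\section{Selection of matched ports}\label{s:sel}

We prove (b) at stage $k+1$. Let $X$ survive window $k$, with reflection $s$ at the start and $s'$ at the end. Selection is effective only if $s'$ fluctuates in the direction in which $\varphi$ varies. The next lemma guarantees this.

\begin{lemma}[Nondegeneracy]\label{l:var}
Condition on a state at time $t_k$ outside an event of negligible probability. For any matrix $\Phi$ and any real $z$,
$$\E\big|\re\tr\Phi^*(s'-s)-z\big|\ge M^{-C}\sigma|\Phi|/m.$$
\end{lemma}

\begin{proof}
Take $|\Phi|=1$, and let $f=\tr\Phi^*(s'-s)$ in a local run. By Lemma \ref{l:one}, $f\prec M^C\sigma/m$. By holomorphy, $\E f=\E f^2=0$. By H\"older's inequality it therefore suffices to prove $\E|f|^2\ge c\sigma^2/m^2$.

Consider the middle time $t$ of the window, and let $\ell=(\nu/\rho_t)^{1/2}$. From now on $S,P,\bar T$ refer to this time, and $B$ is the set closed in the second half. Put
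$$\Xi_{IJ}=S_{IX}\Phi^*S_{XJ},\qquad\mathcal N_{IJ}=|\Xi_{IJ}|^2,\qquad\xi_{IJ}=\tr\Xi_{IJ}S_{IJ}^*.$$
Then $\mathcal N_{IJ}\prec M^C\sigma^4$ for $I,J\ne X$, and the sum over these pairs is $1-o(1)$.

The columns $\chi=S_{\cdot X}\Phi^*$ evolve by $\cL$. By Lemma \ref{l:one} and (T2), $\E\sum_I|I-X|\,|\chi_I|^2\le C\ell$. The same holds for $\Phi^*S_{X\cdot}$. So, with probability at least $1/2$, half of the mass of $\mathcal N$ lies on pairs $I\ne J$ in $B$ within distance $C\ell$ of $X$. Condition on such a state and on $B$.

Project $f$ orthogonally on the functions which are linear in three distinct $\zeta$'s. The projection is
$$\sum_{I,J,K\in B\text{ distinct}}\tr\big(\Xi_{KI}\zeta_IS_{IJ}\zeta_JS_{JK}\zeta_K\big).$$
Using $\E\zeta_{ab}\bar\zeta_{a'b'}=m^{-1}\delta_{aa'}\delta_{bb'}$, its squared norm is
\begin{equation}\label{chaos}
m^{-2}\sum_{I,J,K}\big(\mathcal N_{KI}P_{IJ}P_{JK}+2\re\xi_{KI}\bar\xi_{IJ}P_{JK}\big)+O_\prec(M^C\sigma^2m^{-4}).
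\end{equation}
The error comes from pairing a triangle with its reverse, which produces one trace instead of three.

We have $\|\mathcal N\|_{\HS}+\|\xi\|_{\HS}^2\prec M^C\sigma^2$. By \eqref{rows}, we can replace $P$ by $\bar T$ in the sum at a cost $o(\sigma^2)$. The first term is then at least $c\sigma^2$.

For the second term, let $|u|\le1$ be supported on $B$. Then $(\xi u)_I=\tr S_{IX}\Phi^*(SuS^*)_{XI}$, and $\sum_I|(SuS^*)_{XI}|^2\le1$. So $\|\xi u\|_2\prec M^C\sigma$, and removing the diagonal of $\xi$ does not affect this bound. We apply it to the columns of $\bar T$. The second term is then $\prec M^C\sigma^3\sum_K\|\xi_{K\cdot}\|_2\prec M^C\sigma^3$. Hence \eqref{chaos} is at least $c\sigma^2/m^2$.
\end{proof}

Write $p=k_0$, $a=\varphi(s)^{1/(2p)}$ and $\Phi=s(s^*s)^{p-1}$, so that $|\Phi|\ge a^{2p-1}$. Since $\|s'-s\|\prec M^C\sigma$,
$$\varphi(s')=\varphi(s)+2p\re\tr\Phi^*(s'-s)+O_\prec\big(M^C\sigma^2a^{2p-2}+(M^C\sigma)^{2p}\big).$$
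Let $y_k$ be the mean in (b). Keeping the half of a distribution below its median $z$ lowers the mean by exactly $\E|\varphi(s')-z|$. With $\kappa=M^{-C}\sigma/m$, Lemma \ref{l:var} gives
$$y_{k+1}\le y_k+\E\big[M^C\sigma^2a^{2p-2}+(M^C\sigma)^{2p}-\kappa a^{2p-1}\big].$$
The last term dominates when $a\ge a_*=M^{C'}\sigma m=M^{C'}\delta$. This is the origin of the condition $m^3\ll n$. As $a^{2p-1}\ge\varphi(s)$, we obtain
$$y_{k+1}\le(1-\kappa/2)\,y_k+\kappa a_*^{2p-1}.$$
The constant $C'$ does not depend on $C_2$. So for $C_2>C'$ we get $y_{k+1}\le y_*$. The same expansion bounds the mean before marking by $2y_*$, so the median is at most $4y_*$. This proves (b).

\section{Flow of the conductivity}\label{s:cond}

In this section $w=1/m$, and $X\lesssim Y$ means $X\prec n^{C\e}Y$. During window $k$, lengths are measured in units of $\ell_k$. A local run involves $\lesssim w^{-2}$ ports. The off-diagonal blocks of $S$ and all blocks of $F,\tilde F$ are $\lesssim w$, and $b,\tilde b\lesssim w^2$.

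\subsection{An exact formula.}
By unitarity,
$$\sum_{X,Y}P_{XY}(\sx_X-\sx_Y)^2=2\sum_X\sx_X^2-2m^{-1}\Tr\sx S\sx S^*.$$
Close $J$, normalizing $\sx_J=0$. By \eqref{close}, the mean change of this quantity is $-2\E\tr\tilde F_{JJ}ZF_{JJ}Z^*$. Long jumps and cleanings are negligible, so the truncation in $\beta$ plays no role. The two coordinates contribute equally. If $c_J\in\{1,2\}$ is the rate of $J$, we get
\begin{equation}\label{voigt}
\frac{{\rm d}\beta}{{\rm d}t}=-\frac{4\ell_k^2}\nu\,\E\sum_{J\text{ at }0}c_J\,\tr\tilde F_{JJ}ZF_{JJ}Z^*.
\end{equation}
By \eqref{w1}, the average of the trace over $\zeta_J$ is
\begin{equation}\label{main}
\tilde b(J)b(J)/\gamma_J+w^2\,(\text{trace polynomial in }\tilde F_{JJ},F_{JJ}).
\end{equation}
This is $\lesssim w^4$, which proves the first half of (a). The second half follows from the next proposition, because $k_f\le\log L\le n^{2-C_1\e}$.

\begin{proposition}[Absence of weak localization]\label{p:beta}
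For $k\ge2k_0$, we have $|\beta_{k+1}-\beta_k|\lesssim w^6$.
\end{proposition}

\subsection{Loop observables.}
In window $k$, the \emph{letters} are $F$, $\tilde F$, $S^\circ$ and $S^{\circ*}$. Here $S^\circ$ is $S$ minus its block diagonal part at time $t_k$. All blocks of letters are $\lesssim w$, and their operator norms are $\lesssim1$. Each index of a letter has a side. The sides are (out, out) for $F$, (in, in) for $\tilde F$, (out, in) for $S^\circ$ and (in, out) for $S^{\circ*}$.

\begin{definition}
A \emph{loop} of length $j$, with vertices at the open ports $K_1,\dots,K_j$, is
$$\Gamma=\tr\big(\omega_1Y^1_{K_1K_2}\omega_2Y^2_{K_2K_3}\cdots\omega_jY^j_{K_jK_1}\big).$$
The $Y^i$ are letters, and $\omega_i$ is a word of bounded length in $s_{K_i}(t_k)$ and its adjoint. The loop is \emph{charged} if it contains $F$ or $\tilde F$, and neither of them twice. A vertex is \emph{transparent} if the two indices meeting there are on the same side.
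\end{definition}

The trivial bound on a loop is $w^j$.

\begin{lemma}\label{l:loop}
For $k\ge k_0$, every charged loop of length $j\le8$ is $\lesssim w^{j+1}$.
\end{lemma}

\begin{proof}
We use induction on $j$, and for $j=2$ on the number of letters $F,\tilde F$.

\emph{Closing one port.} Close a port $J$ which is not a vertex, and expand $\Gamma$ by \eqref{close} and \eqref{closeF}. Each factor $Z$ or $Z^*$ comes with one additional letter. So the fluctuation of the increment is $\lesssim w^{j+2}$.

In the mean, terms with only $Z$'s or only $Z^*$'s vanish. Terms with three or more such factors are $\lesssim w^{j+3}$. By \eqref{w1}, a term with one $Z$ and one $Z^*$ equals $\gamma_J^{-1}$ times a product of two loops of total length $j+2$, up to $w^{j+4}$. At least one of the two is charged. If one of them is $b(J)$ or $\tilde b(J)$, or is covered by the induction hypothesis, the product is $\lesssim w^{j+3}$.

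In the remaining case, one factor is a loop of length two made of $S^\circ$ and $S^{\circ*}$, at a transparent vertex $K_i$. The other factor is $\Gamma$, with this vertex moved to $J$ and its word erased. The coefficient of this \emph{transport term} is, according to the side,
$$a_i(K_i,J)=\gamma_J^{-1}\tr S_{K_iJ}^*\omega_iS_{K_iJ}\qquad\text{or}\qquad a_i(K_i,J)=\gamma_J^{-1}\tr S_{JK_i}\omega_iS_{JK_i}^*.$$
Both are $\lesssim w^2$. We can therefore write
\begin{equation}\label{loopstep}
\Gamma'=\sum_{\mathcal V}\prod_{i\in\mathcal V}a_i(K_i,J)\ \Gamma(\text{vertices of }\mathcal V\text{ moved to }J)+e_J.
\end{equation}
The sum runs over all sets of transparent vertices, including the empty one. The error satisfies $e_J\lesssim w^{j+2}$, and its conditional mean is $\lesssim w^{j+3}$. So the accumulated error $e$ of any fixed loop, up to the closing of one of its vertices, is $\lesssim w^{j+1}$.

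\emph{One window.} Iterating \eqref{loopstep} gives the pathwise identity
\begin{equation}\label{loopsweep}
\Gamma_t(K_1,\dots,K_j)=\sum_{J_1,\dots,J_j}\prod_i\cS_i(K_i,J_i)\,(\Gamma_{t_k}+e)(J_1,\dots,J_j).
\end{equation}
At a nontransparent vertex, $\cS_i$ is the identity. At a transparent one it is dominated by $\cS$ or $\tilde\cS$, with equality if $\omega_i=1$. By (T1), the errors $e$ contribute $\lesssim w^{j+1}$.

Consider the part of the sum over $\Gamma_{t_k}$ in which every vertex has moved. It is the normalized trace, over $\lesssim w^{-2}$ ports, of a product of $j$ letters and $j$ diagonal matrices of norm $\lesssim w^2$. So it is $\lesssim w^{2j-2}$, which suffices for $j\ge3$. For $j=2$ it is absent, since a charged loop of length two has a nontransparent vertex. For $j=1$ it is $\lesssim w^2$, by Lemma \ref{l:drift}.

In the other terms, some vertex has not moved. All the $J_i$ then lie within distance $R^C\ell_k$ of it. By (T1), these terms are at most $R^C\max|\Gamma_{t_k}|$. At the end of the window, the change of the unit of length divides a charged loop by at least $M$. Updating the words costs $\lesssim w^{j+1}$. We thus have a contraction by $R^C/M$, and iteration from the trivial bound concludes the proof.
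\end{proof}

\subsection{Expectations of loops.}
Fix $k\ge2k_0$. Let $\E_0$ denote the expectation conditional on the state after stage $k-k_0$ and on all the clocks. Whp no cleaning intervenes, so we ignore it. Marks take effect only after $k_0$ stages. Therefore, \emph{under $\E_0$, the order of the closings and the rates $c_J$ are deterministic up to time $t_{k+1}$.} This is the reason for the delay in the marking rule.

\begin{lemma}\label{l:pred}
In these windows, $P-\E_0P$, $\cS-\E_0\cS$ and $\tilde\cS-\E_0\tilde\cS$ are locally $\lesssim w^2$ in norm. Also $s_X-\E_0s_X\lesssim w$.
\end{lemma}

\begin{proof}
The last claim follows from Lemma \ref{l:flat}. By Lemma \ref{l:one}, $P_{XX}$ moves by $\lesssim w^2$ over these windows. Let $\cE$ be the difference of two conditionally independent copies of $P$. Its entries and first moments are $\lesssim w^2$. Its row sums, column sums and expectation vanish. By \eqref{schur}, \eqref{resolv} and Lemmas \ref{l:window} and \ref{l:contr}, the bound $\|\cE\|\lesssim w^2$ is preserved from one stage to the next. It extends to the sweeps by \eqref{resolv}.
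\end{proof}

We need two kinds of loops: the \emph{bigons} $\tr\omega F_{KK}\omega'\tilde F_{KK}$, and the \emph{quadrilaterals}
$$\Gamma(K,J,K',J')=\tr F_{J'K}S^\circ_{KJ}\tilde F_{JK'}(S^{\circ*})_{K'J'}.$$
For the latter we consider four patterns, according to whether the ties $K=K'$ and $J=J'$ are imposed. The \emph{average} of a quantity with $l$ free ports is the expected sum of its absolute values per open port, multiplied by $w^{2(l-1)}$.

\begin{lemma}\label{l:exp}
In the last $k_0/2$ windows, $\E_0\Gamma$ has average $\lesssim w^4$ for a bigon, and $\lesssim w^6$ for each pattern of quadrilaterals.
\end{lemma}

\begin{proof}
For these loops, the conditional mean of $e_J$ in \eqref{loopstep} is $\lesssim w^{j+4}$. To see this, consider first a term with one $Z$ and one $Z^*$ which is not a transport term. It splits into two charged loops, and each of them gains a factor $w$ by Lemma \ref{l:loop}. Indeed, the only other possibility would be to cut off an arc running from $F$ to $\tilde F$. But by \eqref{closeF}, the two ends of such an arc carry two $Z$'s or two $Z^*$'s, and the mean vanishes.

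A term with three factors $Z,Z^*$ averages to a trace polynomial of total length $j+3$. Each of its monomials contains a charged loop, which gains $w$. Longer terms are trivially $\lesssim w^{j+4}$. Hence $\E_0e\lesssim w^{j+2}$ in \eqref{loopsweep}.

A bigon has no transparent vertex, and the change of unit divides it by at least $M^2$. Updating its words produces charged loops of length three and terms of length at least four. All of these are $\lesssim w^4$. Iteration proves the claim for bigons.

For quadrilaterals, we replace each sweep in \eqref{loopsweep} by its conditional expectation. By Lemma \ref{l:pred}, this changes each row by $\lesssim w$ in $\ell^1$. By Lemma \ref{l:loop}, the cost is $\lesssim w^6$. The term in which all vertices move is $\lesssim w^{2j-2}=w^6$.

In the other terms we apply $\E_0$ and sum over the new vertices. A free vertex contributes a column sum of a sweep, which is at most one. A tie in which at least one vertex moves contributes a factor $\lesssim w^2$, and leads to a pattern with fewer ties. In all remaining terms the pattern is unchanged and some old vertex is a survivor. This has probability at most $4M^{-2}$, independently of $\E_0\Gamma_{t_k}$. The change of unit compensates the change of the density of ports.

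So the average of each pattern is multiplied by $O(M^{-2})$ in a window. The source is $\lesssim w^6$ plus the averages of the patterns with fewer ties. Iterating this triangular system concludes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{p:beta}.}
Apply $\E_0$ to \eqref{main}. The trace polynomial consists of bigons and of products of two charged loops of length one. Its coefficients involve traces of words in $s_J$, which are deterministic up to $w$. So it has average $\lesssim w^4$, by Lemmas \ref{l:loop} and \ref{l:exp}. Also, $\gamma_J$ is deterministic up to $w^2$. It remains to show that $\E_0[\tilde b(J)b(J)]$ has average $\lesssim w^6$.

By Lemma \ref{l:pred},
\begin{equation}\label{bsweep}
b(t)=(\E_0\cS)(b+\vartheta)+\text{error},
\end{equation}
where the error is $\lesssim w^3$ pointwise and $\lesssim w^4$ in root mean square. By \eqref{db}, \eqref{w1} and Lemma \ref{l:loop}, each $\vartheta_J(X)$ has conditional mean $\lesssim w^6$. So the predictable part of $\vartheta$ is $\lesssim w^4$.

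The field $\E_0b$ is local and centered, and resampling a square does not change its sum. The contraction in the proof of Lemma \ref{l:drift} therefore applies to it. This gives $\E_0b,\E_0\tilde b\lesssim w^3$.

We are left with the conditional covariance $\mathfrak c(K,K')$ of $b(K)$ and $\tilde b(K')$. Consider the covariance, with respect to $\zeta_J$, of $\vartheta_J(K)$ and $\tilde\vartheta_J(K')$. By \eqref{w2}, the two terms linear in $Z$ give
$$2w^2\gamma_J^{-1}\re\Gamma(K,J,K',J)+w^2(\text{products of two charged loops of length two}),$$
up to an error $\lesssim w^8$. The other terms give $w^2$ times trace polynomials of total length at least five, whose monomials contain a charged loop. By Lemma \ref{l:loop}, everything except the quadrilateral is $\lesssim w^8$.

Sum over $J$ and use Lemma \ref{l:exp}. Adding $\vartheta,\tilde\vartheta$ then changes $\mathfrak c$ by a quantity of average $\lesssim w^6$. This holds both for free $K,K'$ and for $K=K'$.

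Let $\mathfrak a$ and $\mathfrak a'$ be the averages of $\mathfrak c(K,K')$ and of $\mathfrak c(K,K)$. The sum of $\tilde b$ over a large ball depends only on the variables near its boundary. Hence $\sum_{K'}\mathfrak c(K,K')=0$. In $(\E_0\cS)\,\mathfrak c\,(\E_0\tilde\cS)^T$, we may thus subtract column $K$ of $\E_0\tilde\cS$ from its column $K'$.

By \eqref{rows} and \eqref{kernel}, this difference has $\ell^1$ norm at most $R^C/M$ on the survivors, unless $K$ or $K'$ survives. The exception has probability at most $2M^{-2}$. Using (T1) for the diagonal, we find that one window acts by
$$\mathfrak a_{\rm new}\le R^CM^{-1}\mathfrak a+n^{C\e}w^6,\qquad\mathfrak a'_{\rm new}\le CM^{-2}\mathfrak a'+n^{C\e}(\mathfrak a+w^6).$$
Iteration gives $\mathfrak a,\mathfrak a'\lesssim w^6$ at stage $k$. By \eqref{bsweep}, the same holds throughout window $k$. This proves Proposition \ref{p:beta}, and completes the proof of Theorem \ref{thm:ind}.\qed

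\section{Delocalization and universality}\label{s:end}

\subsection{Reduction to one port.}
After stage $k_f$ there are $O_\prec(M^C\nu)$ open ports, and \eqref{strong} holds whp on the whole torus. We close these ports at rate one until a single port remains.

Whp we have $\gamma_J\ge1/3$ at each of these closings. Indeed, as long as this is true, the proof of Lemma \ref{l:window} gives $\|\cM\|\prec m^{-1/2}$. Let $\mathcal D$ be the symmetric part of $1-P-\cM$. It annihilates the constants and is within $2\delta$ of $1-\bar P$. So it has a spectral gap of at least $M^{-C}$. For two open ports $J,K$ and $u=1_J-1_K$, it follows that $\langle u,\mathcal D^{-1}u\rangle=2+o(1)$. Let $h$ be the extension of $1_J$ which is harmonic for $P+\cM$ at the closed ports. By \eqref{schur}, $\gamma_J=\langle h,\mathcal Dh\rangle$. Then $1=\langle u,h\rangle^2\le(2+o(1))\gamma_J$.

For a basis vector $e_o$ of $\mathbb C^N$, let $\chi_o=\sqrt2\,\Omega(\mathsf K+\ii)^{-1}e_o$, so that $\|\chi_o\|^2=2\pi\varrho(E)$. With $\cL$ the total map to the last port, set
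$$\cQ_\Lambda=\sum_{o\text{ in }\Lambda}(\cL\chi_o)(\cL\chi_o)^*,\qquad\cQ=\cQ_{\mathbb T}.$$
If $\psi$ is the wave with outgoing amplitude $v$ at the last port, then $\langle v,\cQ_\Lambda v\rangle=2\|1_\Lambda\psi\|^2$. Differentiating \eqref{close} shows that $\cQ=\ii(\partial_ES)S^*$, the closed ports being held fixed.

\begin{proposition}\label{p:dwell}
There is $c=c(\e)>0$ such that, for each $\Lambda$, with probability at least $1-n^{-c}$,
$$\big|\Tr\cQ_\Lambda-2\pi\varrho(E)\,n|\Lambda|\big|+\|\cQ\|_{\HS}\le n^{-c}N.$$
\end{proposition}

\begin{proof}
By \eqref{ward} and Lemma \ref{l:one}, closing a port with $\gamma_J\ge1/3$ changes $\langle\chi,\chi'\rangle$ by a centered variable. Its variance is $\prec m^{-1}(\|\chi_J\|^2\|\chi'\|^2+\|\chi\|^2\|\chi'_J\|^2)$. So over one window, or over the final closings, and until Lemma \ref{l:one} ceases to apply,
\begin{equation}\label{iso}
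\E\big|\langle\cL\chi,\cL\chi'\rangle-\langle\chi,\chi'\rangle\big|^2\le m^{-1/2}\|\chi\|^2\|\chi'\|^2.
\end{equation}

We define local truncations $\chi_o^k$, starting from $\chi_o^0=\chi_o$. Group the indices $o$ into squares of side at most $\ell_{k+1}$. Let $\Lambda'$ be the $R^7\ell_{k+1}$-neighborhood of such a square. Evolve $\chi_o^k$ through window $k$ and stage $k+1$ in the system $\cC_i(\Lambda')$. Replace it by zero if a cleaning closes a port, or if the assumption or the event of Lemma \ref{l:one} fails. Then keep only its part within distance $R^6\ell_{k+1}$ of the square. This defines $\chi_o^{k+1}$.

Let $v_k$ be the largest second moment of $(n\ell_k^2)^{-1}\sum_o\|\chi_o^k\|^2$ over the squares of side $\ell_k$. The mean of this sum is bounded. Locality and \eqref{iso} give $v_{k+1}\le C(1+R^CM^{-2}v_k)$, so $v_k$ is bounded.

By the Cauchy--Schwarz inequality, the mean mass lost on the exceptional events is therefore negligible. So is the mass lost by the spatial cutoff. To see this, weight the mass by $\min(\exp(\mathrm{dist}/(R^5\ell_{k+1})),n^Q)$. By (c) and Lemma \ref{l:one}, the weighted mass grows at a bounded rate.

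The discarded pieces evolve further by $\cL$, which does not increase their mean mass. There are at most $n^2$ stages. So we may replace $\chi_o$ by $\chi_o^{k_f}$, evolved only through the final closings.

If $k_f\ge1$, then $L\ge M\ell_{k_f}$. Vectors $\chi_o^{k_f}$ at distance more than $R^8\ell_{k_f}$ are independent and orthogonal. Hence the variance of $\sum_{o\text{ in }\Lambda}\|\chi_o^{k_f}\|^2$ and the mean of $\sum_{o,o'}|\langle\chi_o^{k_f},\chi_{o'}^{k_f}\rangle|^2$ are both at most $R^CM^{-2}N^2$. If $k_f=0$, these bounds are immediate. We conclude with \eqref{iso} for the final closings.
\end{proof}

\subsection{Proof of Theorem \ref{thm:que}.}
Fix a port $X$ and close all the others. Replace $\zeta_X$ by $e^{\ii\alpha}\zeta_X$, with $\alpha$ uniform. Each eigenvector $v$ of $S(E)\zeta_X$ gives an eigenvector $\psi_v$ of $H$ at energy $E$ for exactly one value of $\alpha$. Along this branch, $|{\rm d}\alpha/{\rm d}E|=\langle v,\cQ v\rangle$.

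The event that the exploration at energy $E$ ends at $X$ does not depend on $\zeta_X$. We insert its indicator, change variables from $\alpha$ to $E$, and sum over $X$. For any $f\ge0$, this gives
$$\E\sum_{\lambda_j\in I}f(\psi_j)\ge\frac m{2\pi}\int_I\E\big[\langle v,\cQ v\rangle f(\psi_v)\big]\,{\rm d}E.$$
Here $v$ is uniform on the unit sphere of $\mathbb C^m$ and independent of the exploration.

We have $\|1_\Lambda\psi_v\|^2=\langle v,\cQ_\Lambda v\rangle/\langle v,\cQ v\rangle$. The variable $m\langle v,\cQ_\Lambda v\rangle$ has mean $\Tr\cQ_\Lambda$ and variance at most $\|\cQ\|_{\HS}^2$. Let $f$ be the indicator that $\|1_\Lambda\psi\|^2$ is within $n^{-c}$ of $|\Lambda|/L^2$. By Proposition \ref{p:dwell}, for small $c$ the right side is at least $(1-n^{-c})N\int_I\varrho$. The mean number of all eigenvalues in $I$ is $N\int_I\varrho$. This proves the theorem.\qed

\subsection{Proof of Theorem \ref{thm:univ}.}
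Run the exploration at $E$, and keep its last port open at the nearby energies. Set $\Sigma(y)=S(E+y)S(E)^{-1}$ and $\fm=\ii(\Sigma-1)(\Sigma+1)^{-1}$. This is a rational matrix Herglotz function vanishing at $0$. Hence
$$\fm(y)=\sum_j\frac{y}{1-y/y_j}A_j,\qquad\sum_jA_j=\cQ/2,$$
with $A_j\ge0$ of rank one and $y_j\in(\mathbb R\setminus\{0\})\cup\{\infty\}$. Let $\mathfrak h$ be the same Cayley transform of the Haar unitary $(S(E)\zeta)^{-1}$, which is independent of $\fm$. Every zero $y$ of $\det(\mathfrak h-\fm(y))$ gives an eigenvalue $E+y$ of $H$.

\emph{Absence of poles.} Average over the phase of $\zeta$. The conditional mean number of these zeros in $(-y,y)$ is
\begin{equation}\label{count}
\pi^{-1}\Tr\big(\arctan\fm(y)-\arctan\fm(-y)\big)+\#\{j:|y_j|<y\}.
\end{equation}
This is at least half the number of poles. Its mean is at most $N\int_{E-y}^{E+y}\varrho$. So the number of poles in $(-K/N,K/N)$ is tight for every $K$.

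By Proposition \ref{p:dwell}, $\max_j\|A_j\|=o(N)$ and $\Tr\cQ=2\pi\varrho(E)N(1+o(1))$ in probability. Choose $y$ uniformly in $[K/N,(K+1)/N]$. Separate the poles within $K'/N$ from the others, and let $K'\to\infty$. We get $\fm(\pm y)=\pm y\cQ/2+o(1)$ in trace norm, in probability.

The first term of \eqref{count} is thus $2yN\varrho(E)+o(1)$, and it already accounts for the whole mean density. By Fatou's lemma, with probability tending to one, there is no pole in $(-K/N,K/N)$, and the zeros give all the eigenvalues of $H$ there. As $K$ is arbitrary,
\begin{equation}\label{linear}
(1-o(1))\,\cQ/2\le\fm(y)/y\le(1+o(1))\,\cQ/2\qquad\text{for }|y|\le K/N.
\end{equation}

\emph{Comparison with the circular unitary ensemble.} By \eqref{linear} and monotonicity, we may replace $\fm(y)$ by $y\cQ/2$. Put $\hat\cQ=\cQ/\Tr\cQ$. The zeros are then the $y$ for which $2/(y\Tr\cQ)$ is an eigenvalue of
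$$\hat\cQ^{1/2}\mathfrak h^{-1}\hat\cQ^{1/2}=\sum_{i=1}^m\frac{\cot(\alpha_i/2)}m\,u_iu_i^*,\qquad u_i=\sqrt m\,\hat\cQ^{1/2}v_i.$$
Here $\alpha_i\in(-\pi,\pi]$ and $v_i$ are the eigenangles and eigenvectors of a Haar unitary of size $m$.

Since $\Tr\hat\cQ^2\to0$, the vectors $u_i$ with $|m\alpha_i|\le K'$ are asymptotically orthonormal. Given the angles, the rest of the sum has mean squared Hilbert--Schmidt norm at most
$$\frac C{m^2}\sum_{|m\alpha_i|>K'}\cot^2\frac{\alpha_i}2+C\Tr\hat\cQ^2\,\Big(\frac1m\sum_{|m\alpha_i|>K'}\cot\frac{\alpha_i}2\Big)^2.$$
The first term has mean $O(1/K')$. The second tends to zero in probability, because $m^{-1}\sum_i\cot(\alpha_i/2)$ is a standard Cauchy variable.

So on bounded sets, the rescaled zeros $N\varrho(E)y$ are within $o(1)$ of the points $m\alpha_i/(2\pi)$, in probability. These points converge to the sine process, and the theorem follows.\qed

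\end{document}
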